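\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}
\allowdisplaybreaks
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\bb}{\mathbb}
\newcommand{\ep}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bw}{\boldsymbol{w}}
\newcommand{\step}[1]{\medskip\noindent\underline{#1}:}

\begin{document}

\title[The LLBar equation with thermal noise]{The Landau--Lifshitz--Baryakhtar equation with thermal noise in three dimensions: continuum limit, global solutions and equilibrium}
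\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Landau--Lifshitz--Baryakhtar (LLBar) equation models a ferromagnet at elevated temperature. The fluctuation--dissipation relation prescribes its thermal noise, which is as rough as the gradient of space-time white noise. In three dimensions neither the precession term nor the cubic term is then classically defined. We prove that the finite difference approximations on the three-dimensional torus converge, for all times and every initial datum of regularity $-2/3$, once a single parameter of the free energy is renormalised explicitly. The gyromagnetic ratio and the damping constants need no renormalisation. The limit is a Markov process, irreversible in the presence of precession, which converges in total variation to the $O(3)$ $\Phi^4_3$ measure. We also construct Model J of critical dynamics for almost every value of the conserved magnetisation.
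\end{abstract}
\maketitle

\section{Introduction}

Heat-assisted magnetic recording operates close to the Curie point, where the length of the magnetisation varies and thermal fluctuations are strong. The Landau--Lifshitz--Gilbert equation keeps this length fixed, and is therefore replaced by the Landau--Lifshitz--Bloch equation \cite{Gar97} or by the Landau--Lifshitz--Baryakhtar (LLBar) equation \cite{Bar84}. The latter also accounts for nonlocal damping. For an isotropic material with magnetisation $u(t,x)\in\bb R^3$ it is
\begin{equation}\label{det}
\partial_t u=-\gamma\,u\times H+\lambda_rH-\lambda_e\Delta H,
\qquad H=\Delta u+\frac1{2\chi}(m-|u|^2)u .
\end{equation}
Here $\gamma$ is the gyromagnetic ratio, $\lambda_r$ and $\lambda_e$ are the relativistic and exchange damping constants, $\chi$ is the susceptibility, and $m$ is a real parameter. Soenjaya and Tran \cite{ST23} began the analysis of \eqref{det} by constructing global weak and strong solutions in dimensions up to three. Attractors and the problem on $\bb R^3$ were treated afterwards in \cite{GSTa,XL24}.

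A theory at temperature $\Theta>0$ must include fluctuations. Following Brown \cite{Bro63}, these are chosen so that the Gibbs distribution is stationary. For \eqref{det} this gives
\begin{equation}\label{spde}
\mathrm du=(-\gamma\,u\times H+\Lambda H)\dd t+\sqrt{2\Theta\Lambda}\dd W,
\qquad \Lambda=\lambda_r-\lambda_e\Delta,
\end{equation}
where $W$ is a cylindrical Wiener process on $\bb L^2$. When $\lambda_r=0$, this is Model J of Hohenberg and Halperin \cite{HH77,MM75}, the standard model for the critical dynamics of an isotropic ferromagnet.

Stochastic LLBar equations are studied in \cite{GSTs,XZL26,BEMO26,LX26}. Global well-posedness is known in dimensions up to three, even for data in critical spaces, and invariant measures exist. The noise in these works is coloured in space, so they do not cover \eqref{spde} or its Gibbs distribution. In three dimensions a solution of \eqref{spde} has regularity just below $-1/2$, and both $|u|^2u$ and $u\times\Delta u$ are undefined. In computations the mesh serves as a cut-off, and it is a well-known difficulty of thermal micromagnetics that the results depend on its size \cite{GK03,Oez22}.

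We show that the finite difference approximations of \eqref{spde} on the three-dimensional torus have a limit, provided $m$ is adjusted to the mesh by the formula \eqref{mh}, which does not involve $\gamma$, $\lambda_r$ or $\lambda_e$. The limit exists globally for every initial datum and reduces to \eqref{det} as $\Theta\to0$ (Theorem~\ref{thmA}). It relaxes to the Gibbs distribution, and the precession survives in it (Theorem~\ref{thmB}). Model J is treated in Theorem~\ref{thmC}. We know of no earlier construction of the global dynamics \eqref{spde} with $\gamma\ne0$ in a dimension where it is singular.

The closest results concern reversible equations without precession. The second-order $\Phi^4_3$ equation was solved locally in \cite{Hai14,CC18} and globally in \cite{MW17}. Its lattice approximations are studied in \cite{HM18,ZZ18,GH21}, and its vector version in \cite{SZZ22}. R\"ockner, Yang and Zhu \cite{RYZ21} solved the scalar conservative Cahn--Hilliard equation in two dimensions. The general theory of subcritical equations \cite{BCCH21} concerns short times and mollified noise, and does not identify an invariant measure.

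The precession brings difficulties of its own. The spin current $u\times\nabla u$ does not exist at a fixed time, even for the free field. Multiplication by the gradient of the free field requires an expansion of the solution beyond order $3/2$, which is just where the usual expansion for $\Phi^4_3$ stops. Moreover, several of the new products diverge logarithmically by power counting. We show that these divergences cancel, by the antisymmetry of the cross product and by a lattice identity involving only central differences.

The local theory uses paracontrolled distributions \cite{GIP15,CC18} and chaos estimates in the style of \cite{MWX17}, after a rescaling that makes the couplings small, as in \cite{Kup16,CG25}. The global theory uses no energy estimate. We bound the Gibbs measures by combining Gaussian domination \cite{FSS76} with the forward-backward decomposition of \cite{LZ88}. Bourgain's argument \cite{Bou94,DD03,HM18} then gives global solutions for almost every datum. To reach every datum we prove a Harnack-type inequality, uniform in the mesh, through a coupling by change of measure (compare \cite{Wan13}). It plays the role of the strong Feller property in \cite{HMa18,CHT25}.

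Section~\ref{sec:main} states the results, and Section~\ref{sec:fd} contains the estimates that are uniform in the mesh. The theorems are proved in Sections~\ref{sec:A} and~\ref{sec:B}. Standard tools are recorded in the appendix.

\section{Formulation of the main results}\label{sec:main}

\subsection{Notation}
For $L\in\{1,2,4,\dots\}$ and $\ep\in\{1,\frac12,\frac14,\dots\}$ let $\bb T_{L,\ep}=(\ep\bb Z/L\bb Z)^3$, and let $\bb T_{L,0}=(\bb R/L\bb Z)^3$. The sample is $\bb T=\bb T_{1,0}$ and the mesh is $\bb T_h=\bb T_{1,h}$, with $h\le1/4$. On a lattice, $\int\mathrm dx$ means $\ep^3\sum_x$. The spatial average of $f$ is $\bar f$. Lebesgue and Sobolev spaces are written $\bb L^p$ and $\bb H^s$.

Let $\partial_i^\pm$ be the forward and backward difference quotients, and put
\[
\partial_i=\tfrac12(\partial_i^++\partial_i^-),\qquad \Delta_i=\partial_i^+\partial_i^-,\qquad
\Delta=\textstyle\sum_i\Delta_i,\qquad M_i=1+\tfrac12\ep^2\Delta_i .
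\]
For $\ep=0$ the difference quotients are derivatives. We write $f(x)=\int\hat f(k)e^{ik\cdot x}\dd k$, where $\int\mathrm dk$ is $L^{-3}$ times the sum over the dual group. Fourier multipliers are identified with their symbols. Throughout, $|k|^2$ is the symbol of $-\Delta$, and $\br k=1+|k|$. The function $|k|$ is subadditive, and is comparable to the Euclidean length of the shortest representative of $k$.

Fix a smooth non-increasing $\varphi$ which equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Let $K_{\le j}=\varphi(2^{-j}|k|)$ for $j\ge0$, let $K_{\le j}=0$ for $j<0$, and let $K_j=K_{\le j}-K_{\le j-1}$. The space $\cC^\alpha$ is the completion of the trigonometric polynomials under
$\|f\|_\alpha=\sup_j2^{j\alpha}\|K_jf\|_{\bb L^\infty}$. Our state space is $\cX=\cC^{-2/3}(\bb T;\bb R^3)$. A product $ff'$ is the sum of
\[
f\prec f'=\sum_jK_{\le j-3}f\,K_jf',\quad
f\circ f'=\sum_{|i-j|\le2}K_if\,K_jf',\quad
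f\succ f'=\sum_jK_jf\,K_{\le j-3}f' ,
\]
and $\succeq$ denotes the sum of the last two. Products are matrix products, unless a subscript $\times$ indicates the cross product.

For $f$ on $\bb T_{L,0}$, let $\pi_\ep f$ be the restriction of $\varphi(\ep|k|)f$ to $\bb T_{L,\ep}$. The maps $\pi_\ep$ are uniformly bounded in $\|\cdot\|_\alpha$ by Lemma~\ref{lem:LP}, so $\|\pi_\ep f\|_\alpha\to\|f\|_\alpha$ by density. We write $f_\ep\to f$ if $\|f_\ep-\pi_\ep f\|_\alpha\to0$, and likewise for norms involving time. For initial data we take $\alpha=-2/3$.

We also regard fields on $\bb T_h$ as piecewise constant elements of $\bb H^{-1}(\bb T)$. By Plancherel's identity, $\|f\|_{\bb H^{-3/4}}\lesssim\|f\|_{-2/3}$. Hence $f_h\to f$ implies convergence in $\bb H^{-1}$, and the converse holds if $\|f_h\|_{-3/5}$ is bounded. The constants implied by $\lesssim$ never depend on $h$, $\ep$ or $L$.

\subsection{Main results}
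Fix $\Theta,\chi,\lambda_e>0$, $\lambda_r\ge0$ and $\gamma,m\in\bb R$. Let $W_h(t,x)$ be the average of $W(t)$ over the cell $x+[0,h)^3$. The finite difference scheme on $\bb T_h$ is
\begin{equation}\label{scheme}
\begin{aligned}
\mathrm du_h&=(-\gamma\,u_h\times H_h+\Lambda H_h)\dd t+\sqrt{2\Theta\Lambda}\dd W_h,\\
H_h&=\Delta u_h+\frac1{2\chi}(m_h-|u_h|^2)u_h ,
\end{aligned}
\end{equation}
where
\begin{equation}\label{mh}
m_h=m+5\Theta\,C_h(0)-\frac{5\Theta^2}{\chi}\int_{\bb T_h}C_h^3\dd x,
\qquad C_h(x)=\sum_{k\ne0}\frac{e^{ik\cdot x}}{|k|^2}.
\end{equation}
The two corrections have orders $1/h$ and $\log(1/h)$. The free energy and the Gibbs probability measure are
\[
\cE_h(u)=\int_{\bb T_h}\Big(\frac12\sum_i|\partial_i^+u|^2+\frac{|u|^4-2m_h|u|^2}{8\chi}\Big)\dd x,
\qquad \mu_h(\mathrm du)\propto e^{-\cE_h(u)/\Theta}\dd u .
\]

\begin{definition}\label{def}
Let $u_0\in\cX$. An adapted process $u$ with paths in $C([0,\infty);\cX)$ is a \emph{global renormalised solution} of \eqref{spde} with datum $u_0$ if, whenever $u_h(0)\to u_0$,
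\[
\sup_{0\le t\le T}\|u_h(t)-\pi_hu(t)\|_{-2/3}\to0\quad\text{in probability, for every }T>0 .
\]
\end{definition}

There is at most one such process. We construct it by solving a paracontrolled form of \eqref{spde} in the continuum, namely \eqref{fix} with $\ep=0$, on successive time intervals.

\begin{theorem}\label{thmA}
Let $\lambda_r>0$. For every $u_0\in\cX$, equation \eqref{spde} has a global renormalised solution. As a random element of $C([0,T];\cX)$, it depends continuously in probability on $u_0$. The solutions form a Markov process, whose transition semigroup we denote by $P_t$.

If $u_0\in\bb H^1$ and $\Theta\to0$, then the solution converges in probability in $C([0,T];\cX)$ to the mild solution of \eqref{det}.
\end{theorem}

The second result describes thermal equilibrium.

\begin{theorem}\label{thmB}
The measures $\mu_h$ converge weakly on $\bb H^{-1}$ to a probability measure $\mu$ on $\cX$ with full support, the $O(3)$ $\Phi^4_3$ measure. If $\lambda_r>0$, then the following hold.
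\begin{enumerate}
\item[(i)] The measure $\mu$ is the unique invariant probability measure of $P_t$. For every $u_0\in\cX$ and $t>0$, the law $P_t(u_0,\cdot)$ is equivalent to $\mu$, and it converges to $\mu$ in total variation as $t\to\infty$.
\item[(ii)] The time reversal of the stationary solution has the law of the stationary solution with $\gamma$ replaced by $-\gamma$. The stationary solution is reversible if and only if $\gamma=0$.
\end{enumerate}
\end{theorem}

Without relativistic damping, the mean magnetisation $\bar u$ is conserved.

\begin{theorem}[Model J]\label{thmC}
Let $\lambda_r=0$. There is a dense Borel set $\mathcal M\subset\bb R^3$ with $\mu(\bar u\in\mathcal M)=1$ and the following property. For every $u_0\in\cX$ with $\bar u_0\in\mathcal M$, equation \eqref{spde} has a global renormalised solution, and its law converges in total variation to $\mu(\,\cdot\,|\,\bar u=\bar u_0)$ as $t\to\infty$.
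\end{theorem}

\begin{remark}
No parameter is assumed to be small. The proof needs $\lambda_e>0$, since \eqref{spde} is supercritical in three dimensions when $\lambda_e=0$ and $\gamma\neq0$. We treat only periodic boundary conditions, and we obtain no rates of convergence.
\end{remark}

\section{Finite difference approximation}\label{sec:fd}

Dividing $u$ by $\sqrt\Theta$ and changing the unit of time, we may assume that $\Theta=\lambda_e=1$. This preserves the form of \eqref{scheme} and \eqref{mh}. Put $g=1/(2\chi)$. We shall use the identities
\begin{gather}
u_h\times H_h=u_h\times\Delta u_h,\qquad v\times\Delta v=\sum_i\partial_i^-(v\times\partial_i^+v),\label{id1}\\
f\times\Delta v+v\times\Delta f=-\sum_i\big[2\partial_i(\partial_if\times v)+\Delta_i(v\times M_if)\big].\label{id2}
\end{gather}
On exponentials, \eqref{id2} reduces to $\cos l=\cos(k+l)\cos k+\sin(k+l)\sin k$.

\begin{lemma}\label{lem:sde}
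For every continuous path of $W_h$, the scheme has a global solution, which is continuously differentiable in the datum. Its transition semigroup $P^h_t$ preserves $\mu_h$. The adjoint of $P_t^h$ in $\bb L^2(\mu_h)$ is the semigroup with $-\gamma$ in place of $\gamma$.
\end{lemma}

\begin{proof}
Write $u_h=z+v$ with $z=u_h(0)+\sqrt{2\Lambda}W_h$. By \eqref{id1}, $v$ stays in the range of $\Lambda$, and
\[
\frac12\frac{\mathrm d}{\mathrm dt}\br{v,\Lambda^{-1}v}
=\br{v,H_h}-\gamma\br{\Lambda^{-1}v,u_h\times\Delta u_h}
\le C(h)(1+\|z\|_{\bb L^\infty}^4),
\]
because the term $-g\|v\|_{\bb L^4}^4$ dominates. This gives the first assertion.

For $\gamma=0$ the generator is symmetric in $\bb L^2(\mu_h)$. The vector field $u\mapsto u\times\Delta u$ is divergence free and conserves $\cE_h$, so it is antisymmetric. Thus the semigroups for $\pm\gamma$, killed on leaving a ball, are adjoint. Neither process explodes, so we may let the radius tend to infinity. Invariance follows by testing with the constant function.
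\end{proof}

Let $L\le1/h$ be dyadic with $\lambda:=\lambda_rL^{-2}\le1$, and put $\ep=hL$. On $\bb T_{L,\ep}$ define
$U(t,x)=L^{-1/2}u_h(L^{-4}t,x/L)$. At corresponding times,
\begin{equation}\label{norms}
\|U\|_{-2/3}\lesssim L^{1/6}\|u_h\|_{-2/3},\qquad \|u_h\|_{-2/3}\lesssim L^{1/2}\|U\|_{-2/3}.
\end{equation}
In these variables we write $W$ for the rescaled noise, extended to negative times, and
\begin{gather*}
\Lambda=\lambda+|k|^2,\qquad\omega=\Lambda|k|^2,\qquad S_t=e^{-t\omega},\qquad If(t)=\int_0^tS_{t-s}f(s)\dd s,\\
g_L=gL^{-1},\qquad\gamma_L=\gamma L^{-3/2},\qquad F(U)=g_L|U|^2U,\qquad \sigma(k)=|k|^{-2}1_{|k|>1}.
\end{gather*}
All estimates in this section are uniform in $\lambda\in[0,1]$. Let $\varrho_\tau=(\sigma S_\tau)*(\sigma S_\tau)$, so that $\varrho_\tau(p)\lesssim\br p^{-1}$ by Lemma~\ref{lem:conv}. Set
\[
\theta(\tau)=30g_L^2\int\varrho_\tau\Lambda S_\tau\dd p,\qquad
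c_1=5g_L\int\sigma\dd k,\qquad c_2=\int_0^\infty\theta\dd\tau,
\]
and $c_0=-gm_hL^{-2}+c_1-c_2$. The scheme becomes
\begin{equation}\label{resc}
\mathrm dU=-\big[\omega U+\Lambda\big(F(U)+(c_0-c_1+c_2)U\big)+\gamma_LU\times\Delta U\big]\dd t+\sqrt{2\Lambda}\dd W .
\end{equation}

\begin{lemma}\label{lem:const}
For $0<\tau\le1$,
\[
|c_0|\lesssim L^{-1},\qquad\theta(\tau)\lesssim g_L^2\tau^{-1},\qquad\int_\tau^\infty\theta\lesssim g_L^2\log(2/\tau).
\]
For fixed $L$, each of $c_0$, $\theta(\tau)$ and $\int_\tau^\infty\theta$ converges as $\ep\to0$.
\end{lemma}

\begin{proof}
We have $\theta(\tau)\lesssim g_L^2\int\br pe^{-\tau|p|^4}\dd p$. For $\tau\ge1$ the function $\theta$ decays exponentially, since $\omega\ge1$ on the support of $\sigma$. This proves the assertions on $\theta$.

With $\sigma_0=|k|^{-2}1_{k\ne0}$ and $k_3=-k_1-k_2$, formula \eqref{mh} gives
\[
c_0=-\frac{gm}{L^2}-5g_L\int(\sigma_0-\sigma)
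+10g_L^2\iint\Big[\prod_{l=1}^3\sigma_0(k_l)-\frac{3\sigma(k_1)\sigma(k_2)\Lambda(k_3)}{\omega(k_1)+\omega(k_2)+\omega(k_3)}\Big]\dd k_1\dd k_2 .
\]
Where all $|k_l|>1$, we have $\Lambda(k_3)=\sigma(k_3)\omega(k_3)$, and the integral over this region vanishes by symmetrisation. In the remaining region some $|k_l|\le1$. By the Cauchy--Schwarz inequality its contribution is
$\lesssim(1+\int_{|k|\le1}\sigma_0)\int\sigma_0^2\lesssim L$. Also $\int(\sigma_0-\sigma)\lesssim1$. This bounds $c_0$, and dominated convergence gives the limit.
\end{proof}

We next introduce the stochastic terms of the expansion. Let
\[
Z(t)=\int_{-\infty}^tS_{t-s}1_{|k|>1}\sqrt{2\Lambda}\dd W(s),\qquad
Z^0(t)=\int_0^tS_{t-s}1_{|k|\le1}\sqrt{2\Lambda}\dd W(s).
\]
The components of $Z$ are independent, and their covariance $C(t-s,\cdot)$ has Fourier transform $\sigma S_{|t-s|}$. Define the Wick polynomials
$A=F'(Z)-c_1\mathrm{Id}$ and $B=F(Z)-c_1Z$, and the antisymmetric matrices $X_i$ by $X_i\phi=2\gamma_L\partial_iZ\times\phi$. Put
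\begin{gather*}
Y=-I\Lambda B,\qquad J=-\gamma_LI(Z\times\Delta Z),\qquad R=A\circ Y+c_2Z,\\
G'=-I\Lambda(A\prec Y+R),\qquad G=G'-I\Lambda(A\succ Y)=-I\Lambda(AY+c_2Z).
\end{gather*}
For $0<s<t\le1$ and $D\in\{\Lambda,\partial_l^2,\Delta_lM_l\}$, let
\begin{gather*}
\Gamma_1=A(t)\circ\Lambda S_{t-s}A(s)-\theta(t-s)\mathrm{Id},\\
\Gamma_2=X_i(t)\circ\Lambda S_{t-s}A(s),\qquad\Gamma_3=X_i(t)\circ DS_{t-s}Z_a(s).
\end{gather*}
The \emph{stochastic data} are the following fields, for all choices of indices. Each is listed with its regularity $\alpha$.
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{l|l}
\text{I}& Z:-\frac12;\qquad Y:\frac12;\qquad J:1;\qquad Z^0:2\\ \hline
\text{II}& A,\ X_i\circ Y:-1;\qquad R,\ X_i\circ J,\ X_i\circ G:-\frac12;\\
& Z_a\circ Y_b,\ (M_iZ_a)\circ Y_b,\ Y\circ_\times\partial_i^+Y,\ A\circ J:0\\ \hline
\text{III}&\Gamma_1,\ \Gamma_3:0;\qquad\Gamma_2:-\frac12
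\end{array}
\]
Fix $\kappa=1/100$. Every entry is measured in $\cC^{\alpha-\kappa}$. In time we use the supremum over $[0,1]$ for group I and the $\bb L^{10^4}(0,1)$ norm for group II. For group III we multiply by $(t-s)^{1-\kappa/8}$ and take the $\bb L^{10^4}$ norm in $(t,s)$. Each entry is a monomial in $g_L,\gamma_L$ times a field independent of these couplings. Let $\Xi$ be one plus the sum of the norms of the latter fields.

All these fields lie in finitely many Wiener chaoses and are covariant under translations of the noise. For such a field $V$, put $\Sigma_V(q)=L^{-3}\bb E|\hat V(q)|^2$. The Wick product is denoted by $\diamond$.

\begin{lemma}\label{lem:wick}
Let $V,V'$ be two such fields.
\begin{enumerate}
\item[(i)] If $\Sigma_V\le N^2\br q^{-3-2\alpha}$, then $(\bb E\|V\|_{\alpha-\delta}^n)^{1/n}\lesssim_{n,\delta}NL^\delta$ for all $n\geq1$ and $\delta>0$.
\item[(ii)] If $\hat V''(q)=\int\eta(p,q)\hat V(p)\diamond\hat V'(q-p)\dd p$ with $\eta$ deterministic, then
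\[
\Sigma_{V''}(q)\lesssim\int|\eta(p,q)|^2\Sigma_V(p)\Sigma_{V'}(q-p)\dd p .
\]
\item[(iii)] Let $V,V'$ be Wick monomials of degrees $n,n'\le3$ in the components of $Z(s)$ and $Z(s')$, and let $|\eta(p,q)|\le(\br p+\br q)^{-\nu}$. Let $\hat V_r(q)$ be the part of $\int\eta\,\hat V(p)\hat V'(q-p)\dd p$ with $r$ contractions. If $r<\nu<3$, $n+n'<2\nu+3$ and $\max(n,n')-r\in\{1,2\}$, then
$\Sigma_{V_r}(q)\lesssim\br q^{n+n'-2\nu-3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), note that $\bb E|K_jV(x)|^2\lesssim N^22^{-2j\alpha}$. Hypercontractivity \cite{Nua06} and Bernstein's inequality give $\bb E\|K_jV\|^n_{\bb L^\infty}\lesssim L^32^{3j}(N2^{-j\alpha})^n$. Take $n$ large and sum over $j$.

For (ii), we may assume that each field lies in one chaos. The kernels of $\hat V(p)$ for different $p$ are orthogonal, since they belong to different characters of the translation group. Their tensor products with the kernels of $\hat V'(q-p)$ are then orthogonal too, and symmetrisation is a contraction.

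For (iii), Wick's formula expresses $V_r$ as a finite sum of terms of the form in (ii). Their factors are Wick monomials of degrees $n-r$ and $n'-r$, with momenta $k$ and $q-k$. For $r=0$ the multiplier is $\eta$. For $r=1,2$ it is bounded, by \eqref{conv1}, by
\begin{equation}\label{kern}
\int|\eta(p,q)|\,\sigma^{*r}(p-k)\dd p\lesssim(\br k+\br q)^{r-\nu}.
\end{equation}
A Wick monomial of degree $l\in\{1,2\}$ has $\Sigma\lesssim\br k^{l-3}$. The claim now follows from (ii) and \eqref{conv2}. If one of the degrees is zero, then $k=0$ or $k=q$, and it follows directly from \eqref{kern}.
\end{proof}

\begin{proposition}\label{pro:stoch}
For every $n$, we have $\bb P(\Xi>L^\kappa)\lesssim_nL^{-n}$. For fixed $L$, the stochastic data converge in probability in their norms as $\ep\to0$. The limits define the data for $\ep=0$ and satisfy the same bound.
\end{proposition}

\begin{proof}
We may set $g_L=\gamma_L=1$. Say that $V$ has \emph{order} $\alpha$ if $\Sigma_V\lesssim_\delta L^\delta\br q^{-3-2\alpha+\delta}$ for every $\delta>0$.

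Let $\psi(p,p')$ be the symbol of $\circ$. On the support of $\psi(p,q-p)$ we have $\br p\simeq\br{q-p}\gtrsim\br q$. Moreover, $\psi(p,q-p)=1$ when $|p|\ge2|q|$. Time integrals will be handled by Minkowski's inequality and
\begin{equation}\label{heat}
S_\tau(p)\lesssim\tau^{-1+\delta/4}\br p^{-4+\delta},\qquad0<\tau\le1 .
\end{equation}
With the symmetric tensor $\mathsf t_{abcd}=\delta_{ab}\delta_{cd}+\delta_{ac}\delta_{bd}+\delta_{ad}\delta_{bc}$ and summation over repeated indices, $A_{ab}=\mathsf t_{abcd}{:}Z_cZ_d{:}$ and $B_a=\frac13\mathsf t_{abcd}{:}Z_bZ_cZ_d{:}$. Since $\mathsf t_{abcd}\mathsf t_{a'bcd}=15\delta_{aa'}$, the doubly contracted parts of $A(t,x)A(s,y)$ and $A(t,x)B(s,y)$ are
\begin{equation}\label{thirty}
30\,C(t-s,x-y)^2\,\mathrm{Id}\quad\text{and}\quad30\,C(t-s,x-y)^2Z(s,y).
\end{equation}

\step{Step 1. The basic fields}
We have $\Sigma_Z\lesssim\br q^{-2}$ and $\Sigma_A\lesssim\br q^{-1}$, while $\Sigma_{Z^0}$ is bounded and supported in $|q|\le1$.

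The time kernel $\phi_t(s)=1_{[0,t]}(s)S_{t-s}(q)$ satisfies $\|\phi_t\|_{\bb L^2}^2\lesssim\br q^{-4}$. For $\Omega>0$, Young's inequality gives $\iint\phi(s)\phi(s')e^{-\Omega|s-s'|}\le2\Omega^{-1}\|\phi\|_{\bb L^2}^2$. In the variances of $Y$ and $J$, we apply this with $\Omega$ equal to the sum of $\omega$ over the momenta of the factors $Z$. Let $N\gtrsim\br q$ be the dyadic size of the largest of these momenta, so that $\Omega\gtrsim N^4$. The symmetrised symbol of $Z\times\Delta Z$ is bounded by $\big||k_1|^2-|k_2|^2\big|\lesssim|q|N$. Hence
\[
\Sigma_Y\lesssim\sum_NN^{-4}\lesssim\br q^{-4},\qquad
\Sigma_J\lesssim\br q^{-4}\sum_N|q|^2N^2\cdot N^{-4}\cdot N^{-1}\lesssim\br q^{-5}.
\]
For increments between $t$ and $t'$, the bounds in group I gain a factor $\min(1,|t-t'|\br q^4)$. For $Y$ and $J$ this follows on replacing $\phi_t$ by $\phi_t-\phi_{t'}$. Lemma~\ref{lem:wick}(i) and Kolmogorov's criterion therefore control group I, with a positive H\"older exponent in time.

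\step{Step 2. Parts without contractions}
Suppose that $V,V'$ have orders $\alpha,\alpha'$ with $\alpha+\alpha'>-3/2$. By Lemma~\ref{lem:wick}(ii), the uncontracted part of $V\circ V'$ has order $\alpha+\alpha'$. This covers the uncontracted parts in group II, except that of $X_i\circ G$.

For group III, use \eqref{heat} with $\delta=\kappa/2$. Apply Lemma~\ref{lem:wick}(iii), with $\nu=2-\delta$ for $\Gamma_1$ and $\nu=1-\delta$ for $\Gamma_2,\Gamma_3$. After multiplication by $(t-s)^{1-\kappa/8}$, the uncontracted parts have order $\alpha-\kappa/2$.

\step{Step 3. Convergent contractions}
By \eqref{heat}, Lemma~\ref{lem:wick}(iii) applies with $r=1$ and $\nu=2-\delta$ to $Z_a\circ Y_b$, $(M_iZ_a)\circ Y_b$, $A\circ Y$ and $\Gamma_1$. It applies with $r=1,2$ and $\nu=3-2\delta$ to $Y\circ_\times\partial_i^+Y$. This gives the listed orders, again with a loss of $\kappa/2$ for $\Gamma_1$.

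In the singly contracted part of $A\circ J$, the momenta entering $J$ are $k-p$ and $q-k$. Its symbol is therefore bounded by $|q-p|(|q-p|+2|q-k|)$. By \eqref{heat} and \eqref{conv1}, the resulting multiplier satisfies \eqref{kern} with $r=1$ and $\nu=2-\delta$. So this part has order $0$.

\step{Step 4. Contractions that vanish}
The mean of $\Gamma_1$ is zero by \eqref{thirty} and the definition of $\theta$. The mean of $\Gamma_3$ is zero because $\partial_i$ is odd and $D$ is even. The means of $Y\circ_\times\partial_i^+Y$ and $A\circ J$ vanish because the alternating tensor $\epsilon_{abc}$ is contracted with a tensor symmetric in $b,c$.

For the other products containing $X_i$, we use Gaussian integration by parts. If $V$ is a polynomial functional of $Z$ up to time $t$, then
\begin{equation}\label{ibp}
\hat Z_b(t,p)\,V=\hat Z_b(t,p)\diamond V+\mathrm D_\phi V,\qquad
\phi(s,y)=e_b\,\sigma(p)S_{t-s}(p)e^{-ip\cdot y},
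\end{equation}
where $\mathrm D_\phi$ is the derivative with respect to $Z$ in the direction $\phi$. In $X_i\circ V$, the term $\mathrm D_\phi V_c$ is contracted with $\epsilon_{abc}$. Both $\partial B_c/\partial Z_b=A_{cb}$ and $\partial A_{cd}/\partial Z_b$ are symmetric in $b,c$. Thus $X_i\circ Y$ and $\Gamma_2$ have no contracted part.

\step{Step 5. The first chaos of $R$}
By \eqref{thirty}, its Fourier transform is
\[
c_2\hat Z(t,q)-\int_0^t\theta(t-s,q)\hat Z(s,q)\dd s,\qquad
\theta(\tau,q)=30\int\varrho_\tau(p)\psi(p,q-p)(\Lambda S_\tau)(q-p)\dd p .
\]
Note that $\theta(\tau,0)=\theta(\tau)$. We use the mean value theorem where $|p|\ge2\br q$, and estimate the two terms separately elsewhere. This gives
\[
\int_0^1|\theta(\tau,q)-\theta(\tau)|\dd\tau\lesssim\int\br p^{-3}\min\Big(1,\frac{\br q}{\br p}\Big)\dd p\lesssim\log(2\br q).
\]
After replacing $\theta(\tau,q)$ by $\theta(\tau)$, we are left with
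\[
\int_0^t\theta(t-s)\big(\hat Z(t,q)-\hat Z(s,q)\big)\dd s+\hat Z(t,q)\int_t^\infty\theta .
\]
By Lemma~\ref{lem:const} and the increment bound for $Z$, the field $R(t)/\log(2/t)$ has order $-1/2$. The logarithm belongs to $\bb L^{10^4}(0,1)$.

\step{Step 6. The first chaos of $X_i\circ J$}
By \eqref{ibp}, its Fourier transform is a constant multiple of $\int_0^t\eta(t-s,q)\hat Z(s,q)\dd s$, where
\[
\eta(\tau,q)=\int\psi(p,q-p)\,\partial_i(p)\sigma(p)\,(|p|^2-|q|^2)\,S_\tau(p)S_\tau(q-p)\dd p .
\]
The region $|p|<2\br q$ contributes $O(1)$ to $\int_0^1|\eta|\dd\tau$, since there $\br p\simeq\br q$. In the complementary region $\psi=1$. If we replace $S_\tau(q-p)$ by $S_\tau(p)$ there, the integrand becomes odd and its integral vanishes. The time integral of the error is $\lesssim\int_{|p|\ge2\br q}|q||p|^{-4}\dd p\lesssim1$. So this part has order $-1/2$.

\step{Step 7. The product $X_i\circ G$}
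The bounds for $A,Y,R$ and Lemma~\ref{lem:LP} give $\bb E\|G(t)\|_{1-\delta}^2\lesssim L^\delta$. Since $\Sigma_{X_i}\lesssim1$, Lemma~\ref{lem:wick}(ii) bounds $\Sigma(q)$ for the uncontracted part by a multiple of
\[
\int_{\br p\gtrsim\br q}\Sigma_G(p)\dd p\lesssim L^\delta\br q^{-2+2\delta}.
\]
For the contracted part, we have
\[
\mathrm D_\phi G=-I\Lambda\big[(\mathrm D_\phi A)Y+c_2\phi\big]+I\Lambda\big[A\,I\Lambda(A\phi)\big].
\]
The first bracket is symmetric in $b,c$ and contributes nothing. The second gives
\[
2\iint_{0<s'<s<t}\int\eta(k,q)\,\epsilon_{abc}\big[\hat A(s,q-k)\hat A(s',k)\big]_{cb}\dd k\dd s'\dd s,
\]
where now
\[
\eta(k,q)=\int\psi(p,q-p)(\partial_i\sigma S_{t-s'})(p)\,(\Lambda S_{t-s})(q-p)\,(\Lambda S_{s-s'})(k-p)\dd p .
\]
By \eqref{heat} and \eqref{conv1},
$|\eta|\lesssim[(t-s)(s-s')]^{-1+\delta/4}(\br k+\br q)^{-2+2\delta}$.
The mean vanishes by \eqref{thirty}, and the other two chaos components have order $0$ by Lemma~\ref{lem:wick}(iii). Hence $X_i\circ G$ has order $-1/2$.

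\step{Step 8. Conclusion}
By Lemma~\ref{lem:wick}(i), $(\bb E\,\Xi^n)^{1/n}\lesssim_{n,\delta}L^\delta$, even if the spaces $\cC^{\alpha-\kappa}$ are replaced by $\cC^{\alpha-3\kappa/4}$. Markov's inequality gives the tail bound.

Now fix $L$ and a frequency $q$. We have expressed each Fourier coefficient as an iterated series over momenta, with the subtractions of Steps 5 and 6. Every single term converges in mean square as $\ep\to0$, because the symbols and the Fourier modes of the noise converge. The majorants above show that the tails of these series are small uniformly in $\ep$. Thus each Fourier coefficient converges in mean square, and hence in all moments. Convergence in the time norms follows by dominated convergence for groups II and III, and from the H\"older bound for group I. The spare regularity $\kappa/4$ makes the high frequencies uniformly small, which completes the proof.
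\end{proof}

We turn to the deterministic estimates, which also hold for $\ep=0$. For $s>0$, let $E^s$ be the completion of the trigonometric polynomials with coefficients in $C([0,1])$ under
\[
\|w\|_{E^s}=\sup_{0<t\le1}\big(\|w(t)\|_{-2/3}+t^{s/4+1/6}\|w(t)\|_s\big).
\]
By interpolation, this norm controls $t^{1/6}\|w(t)\|_{\bb L^\infty}$, and also $t^{r/4+1/6}\|w(t)\|_r$ for $0<r\le s$.

\begin{lemma}\label{lem:det}
The following estimates hold.
\begin{enumerate}
\item[(i)] Let $D$ be as in Lemma~\ref{lem:LP}, of order $d$. If $0<\alpha<1$ and $r+r'+d-\alpha<3.9$, then for $0<\tau\le1$,
\[
\|V\circ DS_\tau(f\prec V')-f\,(V\circ DS_\tau V')\|_{\bb L^\infty}\lesssim\tau^{-39/40}\|f\|_\alpha\|V\|_{-r}\|V'\|_{-r'} .
\]
\item[(ii)] If $r<2/3$, then
$\|(ff')\circ V-f(f'\circ V)-f'(f\circ V)\|_{\bb L^\infty}\lesssim\|f\|_{1/3}\|f'\|_{1/3}\|V\|_{-r}$.
\item[(iii)] If $\rho\ge2/3$, $\beta\geq0$ and $\max(s+\rho,\beta+\rho-2/3)\le3.95$, then
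\[
\|If\|_{E^s}\lesssim\big\|t^{\beta/4}\|f(t)\|_{-\rho}\big\|_{\bb L^{100}(0,1)} .
\]
\item[(iv)] Let $\cQ v(t)=\int_0^t\theta(t-s)v(s)\dd s-c_2v(t)$. Then
\begin{equation}\label{Q}
I\Lambda\cQ v(t)=\int_0^tQ_{t-s}\Lambda v(s)\dd s,\qquad
Q_\tau=\int_0^\tau\theta(s)(S_{\tau-s}-S_\tau)\dd s-S_\tau\int_\tau^\infty\theta .
\end{equation}
For $\ep=0$ we take \eqref{Q} as the definition of $I\Lambda\cQ$. In all cases,
$\|I\Lambda\cQ v\|_{E^{5/3}}\lesssim g_L^2\sup_tt^{1/6}\|v(t)\|_{\bb L^\infty}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathsf k$ be the kernel of $K_jDS_\tau$. The value of $K_jDS_\tau(f\prec V')-fK_jDS_\tau V'$ at $x$ is
\[
\sum_{|l-j|\le3}\int\mathsf k(x-y)\big(K_{\le l-3}f(y)-f(x)\big)K_lV'(y)\dd y .
\]
The middle factor is $\lesssim(2^{-j}+|x-y|)^\alpha\|f\|_\alpha$. By \eqref{kernel}, the sum is
$\lesssim\tau^{-39/40}2^{j(d+r'-\alpha-3.9)}\|f\|_\alpha\|V'\|_{-r'}$.
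Multiplying by $K_iV$ and summing over $|i-j|\le2$ proves (i).

If $\mathsf k$ is the kernel of $K_j$ with $j\ge1$, then
\[
\big(K_j(ff')-fK_jf'-f'K_jf\big)(x)=\int\mathsf k(x-y)(f(y)-f(x))(f'(y)-f'(x))\dd y .
\]
This is $\lesssim2^{-2j/3}\|f\|_{1/3}\|f'\|_{1/3}$. The left-hand side obeys the same bound for $j=0$, and (ii) follows.

Part (iii) follows from H\"older's inequality and the bound $\|S_\tau f\|_r\lesssim\tau^{-(r+\rho)/4}\|f\|_{-\rho}$, used with $r=-2/3$ and $r=s$.

Identity \eqref{Q} is Fubini's theorem. In $Q_\tau$, for $s\le\tau/2$ the operator $K_j(S_{\tau-s}-S_\tau)$ has norm $\lesssim s2^{4j}e^{-c\tau2^{4j}}$ on $\bb L^\infty$. For $s\ge\tau/2$ we use $\theta(s)\lesssim g_L^2/\tau$. Thus $K_jQ_\tau$ has norm $\lesssim g_L^2\log(2/\tau)(1+\tau2^{4j})^{-1}$. Consequently, for $r\in\{-2/3,5/3\}$,
\[
\|Q_\tau\Lambda v\|_r\lesssim g_L^2\log(2/\tau)\,\tau^{-(r+2)/4}\|v\|_{\bb L^\infty} .
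\]
Integration in time gives (iv).
\end{proof}

We now rewrite \eqref{resc} on the time interval $[0,1]$. Put
\begin{gather*}
U=Z+v,\qquad v=Y+w,\qquad v_0(t)=S_t(U(0)-Z(0))+Z^0(t),\qquad\Pi(v)=F'(v)+c_0\mathrm{Id},\\
\cP(v)=-\Lambda(\Pi(v)\prec Z)+\sum_i\big[\partial_i(X_i\succ v)+\gamma_L\Delta_i(v\prec_\times M_iZ)\big].
\end{gather*}
We have $F(U)-c_1U=B+Av+F'(v)Z+F(v)$. By \eqref{id1} and \eqref{id2}, the mild form of \eqref{resc} is equivalent to
\begin{align}
w&=J+G'-I\Lambda(A\succ v)+I\cP(v)+w^\sharp,\label{sys1}\\
w^\sharp&=v_0-I\Lambda\big[(A\circ w+c_2v)+A\prec w+\Pi(v)\succeq Z+F(v)+c_0v\big]\label{sys2}\\
&\quad+I\sum_i\big[\partial_i(X_i\circ v+X_i\prec v)+\gamma_L\Delta_i(v\succeq_\times M_iZ)-\gamma_L\partial_i^-(v\times\partial_i^+v)\big].\nonumber
\end{align}
Inserting \eqref{sys1} into the two most singular products gives
\begin{align}
A\circ w+c_2v&=A\circ J+A\circ(G'+I\cP(v)+w^\sharp)-\int_0^t\big[\Gamma_1v(s)+\mathrm{com}\big]\dd s-\cQ v,\label{res1}\\
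X_i\circ v&=X_i\circ(Y+J+G)+X_i\circ w^\sharp-\int_0^t\big[\Gamma_2w(s)+\mathrm{com}\big]\dd s+X_i\circ I\cP(v).\label{res2}
\end{align}
Here $\mathrm{com}$ denotes the corresponding commutator from Lemma~\ref{lem:det}(i), with $\tau=t-s$. In the same way, the components of $X_i\circ I\cP(v)$ are linear combinations of entries of $\int_0^t[f(s)\Gamma_3+\mathrm{com}]\dd s$, where $f$ is a component of $\Pi(v)$ or of $\gamma_Lv$.

We make these substitutions in \eqref{sys2}, and expand $F'(v)\circ Z$ as in Lemma~\ref{lem:det}(ii). We then replace the last term of \eqref{sys1} by the right-hand side of \eqref{sys2}. The result is an equation
\begin{equation}\label{fix}
\bw=(v_0,v_0)+\Psi(\bw),\qquad\bw=(w,w^\sharp)\in E^{3/4}\times E^{5/3},
\end{equation}
which involves the noise only through the stochastic data. For $\ep>0$, any solution satisfies \eqref{sys1}. So \eqref{res1} and \eqref{res2} hold for it, and $Z+Y+w$ is the solution of \eqref{resc}.

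\begin{proposition}\label{pro:local}
For every $\ep\ge0$, $\Psi=\Psi_0+\dots+\Psi_3$, where $\Psi_n$ is given by a bounded $n$-linear map. Its norm is $\lesssim L^{-1}\Xi^4$ for $n\le2$. Both components of $\Psi_3(\bw)$ equal $-I\Lambda F(w)$, and its norm is $\lesssim L^{-1}$.

Moreover, there are constants $L_0,C_0$ with the following property. Suppose that
\begin{equation}\label{adm}
L\ge L_0,\qquad\Xi\le2L^\kappa,\qquad\|U(0)\|_{-2/3}\le2L^{1/3}.
\end{equation}
Then \eqref{fix} has a unique solution with $\|\bw\|\le C_0L^{1/3}$, and $\sup_t\|U(t)\|_{-2/3}\lesssim L^{1/3}$. Two such solutions with the same noise satisfy
\begin{equation}\label{lip}
\|U-U'\|_{E^{3/4}}\lesssim\|U(0)-U'(0)\|_{-2/3}.
\end{equation}
If $L$ is fixed, and the stochastic data and $U(0)$ converge as $\ep\to0$ subject to \eqref{adm}, then $U$ converges in $C([0,1];\cC^{-2/3})$ to the solution for $\ep=0$.
\end{proposition}

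\begin{proof}
Every term of $\Psi$ contains one of the factors $g_L,\gamma_L,c_0$, and at most four stochastic data. In the following multilinear estimates we suppress these factors, and the norm of $\bw$. Thus
\[
\|v\|_{\bb L^\infty}\lesssim t^{-1/6},\qquad\|v\|_{1/3}\lesssim t^{-1/4},\qquad
\|\Pi(v)\|_{1/3}\lesssim t^{-5/12},\qquad\|w\|_{3/4}\lesssim t^{-17/48}.
\]
Lemma~\ref{lem:det}(iii) with $(\rho,\beta)=(3+\kappa,2/3)$ bounds $I\Lambda(A\succ v)$ in $E^{3/4}$. With $(\rho,\beta)=(5/2+2\kappa,4/3)$ it bounds $G'$ and $I\cP(v)$ in $E^{5/4}$. This treats \eqref{sys1}.

In \eqref{sys2}, the term $I\Lambda\cQ v$ is covered by Lemma~\ref{lem:det}(iv). For the other terms we use part (iii) with $s=5/3$ and $(\rho,\beta)=(9/4+\kappa,7/3+\kappa)$. We must therefore estimate the terms under $\Lambda$ or $\Delta_i$ in $\cC^{-1/4-\kappa}$, and those under a first difference in $\cC^{-5/4-\kappa}$. The permitted bound is $t^{-7/12-\kappa/4}$ times a function in $\bb L^{100}(0,1)$.
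\begin{enumerate}
\item[(a)] Lemma~\ref{lem:LP} and the four bounds above apply directly to $A\prec w$, $\Pi(v)\succ Z$, $c_0\circ Z$, $v\succ_\times M_iZ$, $X_i\prec v$ and $F(v)+c_0v$. They also apply to the two paraproducts in $v\times\partial_i^+v$. The worst weight is $t^{-1/2}$.
\item[(b)] In $v_a\circ Z_b=Y_a\circ Z_b+w_a\circ Z_b$, the first term is one of the data. The second is bounded in $\bb L^\infty$ by $\|w\|_{3/4}$. The same holds with $M_iZ$ in place of $Z$. By Lemma~\ref{lem:det}(ii),
\[
\|F'(v)\circ Z\|_{-\kappa}\lesssim\|v\|_{1/3}\max_{a,b}\|Y_a\circ Z_b\|_{-\kappa}+\|v\|_{\bb L^\infty}\|w\|_{3/4}+\|v\|_{1/3}^2 .
\]
The worst weight is $t^{-25/48}$.
\item[(c)] In $v\circ_\times\partial_i^+v$, the term with two factors $Y$ is one of the data. The mixed terms are bounded by $\|w\|_{3/4}$. The last term is bounded by $\|w\|_{3/4}\|w\|_{1/4+\kappa}\lesssim t^{-7/12-\kappa/4}$.
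\item[(d)] The first terms on the right of \eqref{res1} and \eqref{res2} are data. The second terms are classical products, because $5/4>1+\kappa$ and $5/3>3/2+\kappa$. Their worst weight is $t^{-7/12}$.
\item[(e)] The products $\Gamma_1v(s)$, $\Gamma_2w(s)$ and $f(s)\Gamma_3$ lie in $\cC^{-\kappa}$, $\cC^{-1/2-\kappa}$ and $\cC^{-\kappa}$, respectively. For the three commutators we take $\alpha=1/3$, $3/4$ and $1/3$ in Lemma~\ref{lem:det}(i). In each case $r+r'+d-\alpha\le3.77$. So every integrand is bounded by $(t-s)^{-1+\kappa/8}s^{-5/12}$ times a function in $\bb L^{10^4}(\mathrm dt\dd s)$. Since $\kappa/8>10^{-4}$, H\"older's inequality in $s$ gives the weight $t^{-5/12}$.
\end{enumerate}
This proves the bounds on $\Psi_n$.

Under \eqref{adm}, $\|v_0\|_{E^{5/3}}\lesssim L^{1/3}$. On a ball of radius $C_0L^{1/3}$,
\begin{equation}\label{small}
\|\Psi-\Psi_3\|\lesssim L^{-1/3+4\kappa},\qquad\|\Psi_3\|\lesssim1,\qquad\mathrm{Lip}\,\Psi\lesssim L^{-1/3}.
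\end{equation}
For suitable $C_0$ and $L_0$, the contraction principle gives the solution and \eqref{lip}, with $\mathrm{Lip}\,\Psi\le1/2$.

Finally, the right-hand side of \eqref{fix} is a finite sum of uniformly bounded multilinear expressions in $U(0)$, the stochastic data and $\bw$. If the arguments are trigonometric polynomials, only finitely many frequencies occur. The expressions then converge as $\ep\to0$, by the convergence of the symbols and Lemma~\ref{lem:const}. By density, they converge for all convergent arguments. Indicating $\ep$ by a superscript, we obtain
\[
\|\bw^\ep-\pi_\ep\bw^0\|\le2\|(v^\ep_0,v^\ep_0)+\Psi^\ep(\pi_\ep\bw^0)-\pi_\ep\bw^0\|\to0 .\qedhere
\]
\end{proof}

The local theory also gives uniform bounds on the Gibbs measures.

\begin{proposition}\label{pro:gibbs}
For every $n$, $\ \sup_h\int\|u\|_{-3/5}^n\,\mu_h(\mathrm du)<\infty$.
\end{proposition}

\begin{proof}
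By Theorem~\ref{thm:FSS}, $K_j(u-\bar u)(x)$ is sub-Gaussian under $\mu_h$, with variance parameter $\lesssim2^j$. As in Lemma~\ref{lem:wick}(i), all moments of $\|u-\bar u\|_{-3/5}$ are bounded. It remains to estimate $\bar u$.

\step{Very large means}
Since $|m_h|\lesssim1/h$, we have $\cE_h\ge\frac g8\|u\|_{\bb L^4}^4-Ch^{-2}$. On the set where all $|u(x)|\le1$, which has Lebesgue measure at least one, $\cE_h\le Ch^{-2}$. Integrating site by site gives
\[
\int\exp\big(g\|u\|_{\bb L^4}^4/16\big)\dd\mu_h\le\exp\big(Ch^{-3}\log(1/h)\big).
\]
Hence $\mu_h(|\bar u|>r)\lesssim e^{-gr^4/32}$ for $r\ge h^{-5/6}$.

\step{Intermediate means}
It now suffices to prove, for large dyadic $L\le1/h$, that
\begin{equation}\label{shell}
\mu_h\big(\tfrac12L^{5/6}<|\bar u|\le L^{5/6}\big)\lesssim_nL^{-n}.
\end{equation}
The measure $\mu_h$ does not depend on $\gamma$ or $\lambda_r$. We may therefore use the stationary solution with $\gamma=0$ and $\lambda_r=L^2$, for which $\lambda=1$. Averaging \eqref{resc} in space gives, for a function $f$,
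\[
\bar U(1)-\bar U(0)=\int_0^1f(U)\dd t+\cN,\qquad\cN=\overline{Z^0}(1).
\]
Here $\cN$ is a centred Gaussian vector with covariance $2L^{-3}\mathrm{Id}$. By reversibility, $\bar U(0)-\bar U(1)=\int_0^1f(U)\dd t+\cN'$, where $\cN'$ has the law of $\cN$. Therefore
\begin{equation}\label{LZ}
\bar U(1)-\bar U(0)=\tfrac12(\cN-\cN').
\end{equation}

Put $\mathsf M=\bar U(0)$. The event in \eqref{shell} is $\frac12L^{1/3}<|\mathsf M|\le L^{1/3}$. By \eqref{norms} and Proposition~\ref{pro:stoch}, outside an event of probability $O(L^{-n})$ we also have $\|U(0)-\mathsf M\|_{-2/3}\le L^{1/4}$ and $\Xi\le L^\kappa$. Then \eqref{small} gives $\|w-\mathsf M\|_{E^{3/4}}\lesssim L^{1/4}$. Replacing $w$ by $\mathsf M$ in $\Psi_3$ costs $O(L^{-1+2/3+1/4})$. Since $\bar Z=0$ and $|\bar Y(1)|\lesssim L^{-1+\kappa}$, equation \eqref{fix} yields
\[
\bar U(1)-\bar U(0)=\cN-g_L|\mathsf M|^2\mathsf M+O(L^{-1/12}).
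\]
The cubic term has modulus at least $g/8$. Comparison with \eqref{LZ} forces $|\cN|+|\cN'|\ge g/8$ for large $L$. This has probability $\lesssim e^{-cL^3}$, which proves \eqref{shell}.
\end{proof}

\section{Proof of Theorem~\ref{thmA}}\label{sec:A}

We continue to allow $\lambda_r=0$, and enlarge $L_0$ so that $L_0^2\ge\lambda_r$. By \eqref{norms}, there is $c_*>0$ such that $\|u_h\|_{-2/3}\le c_*L^{1/6}$ implies $\|U\|_{-2/3}\le L^{1/3}$. The next inequality compares solutions with different data.

\begin{proposition}\label{pro:harnack}
Let $L_0\le L\le1/h$ and $\tau=L^{-4}$. Let $\xi,\zeta$ be fields on $\bb T_h$ with $\|\xi\|_{-2/3},\|\zeta\|_{-2/3}\le c_*L^{1/6}$. If $\lambda_r=0$, assume also that $\bar\xi=\bar\zeta$. Then, for every measurable $f$ with $0\le f\le1$,
\begin{equation}\label{harnack}
P^h_\tau f(\xi)\le CL^{-1}+C(L)\big(P_\tau^hf(\zeta)\big)^{1/2}.
\end{equation}
Neither constant depends on $h$, and $C$ does not depend on $L$.
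\end{proposition}

\begin{proof}
We work in the rescaled variables, keeping the names $\xi,\zeta$. Let $\Phi_t$ be the flow of \eqref{resc}. The process $\Phi_t(\zeta+t(\xi-\zeta))$ starts at $\zeta$ and equals $\Phi_1(\xi)$ at time $1$. Since the noise is additive, it solves \eqref{resc} with the additional adapted drift
\[
\ell(t)=\mathrm D\Phi_t\big(\zeta+t(\xi-\zeta)\big)(\xi-\zeta).
\]
If $\lambda_r=0$, this drift has mean zero, because the flow conserves the mean.

On $\{\Xi\le L^\kappa\}$, estimate \eqref{lip} gives $\|\ell(t)\|_{\bb L^\infty}\lesssim t^{-1/6}L^{1/3}$. On this event, therefore, $\int_0^1\|(2\Lambda)^{-1/2}\ell\|_{\bb L^2}^2\dd t<N_L$, for a constant $N_L$ independent of $h$. Let $\tilde U$ solve the equation from $\zeta$ with the drift $\ell$, switched off when the running integral reaches $N_L$.

By Girsanov's theorem, there is a probability measure $\bb Q\sim\bb P$ under which $\tilde U$ has the law of the solution of \eqref{resc} from $\zeta$. It satisfies $\bb E_{\bb Q}(\mathrm d\bb P/\mathrm d\bb Q)^2\le e^{N_L}$. On $\{\Xi\le L^\kappa\}$ we have $\tilde U(1)=\Phi_1(\xi)$. Hence, by the Cauchy--Schwarz inequality,
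\[
\bb Ef(\Phi_1(\xi))\le\bb P(\Xi>L^\kappa)+e^{N_L/2}\big(\bb E_{\bb Q}f(\tilde U(1))\big)^{1/2}.
\]
Proposition~\ref{pro:stoch} now gives \eqref{harnack}.
\end{proof}

\step{Construction by successive steps}
Fix $T>0$, $L\ge L_0$ and $\xi\in\cX$. Let $\Xi^{(n)}$ be the quantity $\Xi$ for the rescaled noise shifted in time by $n$. Starting from the rescaled datum, we solve \eqref{fix} with $\ep=0$ on the intervals $[n,n+1]$, $0\le n<TL^4$, as long as
\begin{equation}\label{steps}
\|U(n)\|_{-2/3}\le L^{1/3}\quad\text{and}\quad\Xi^{(n)}\le L^\kappa .
\end{equation}
Let $\Omega_{L,T}(\xi)$ be the event that all the steps can be made. On it we obtain a path $u\in C([0,T];\cX)$.

Suppose that $u_h(0)\to\xi$. Every subsequence of meshes has a further subsequence along which the stochastic data of all steps converge almost surely. The thresholds in \eqref{steps} are half of those in \eqref{adm}. So Proposition~\ref{pro:local} shows, by induction on $n$, that the lattice solutions converge up to the first failure of \eqref{steps}. In particular, $u_h\to u$ in probability on $\Omega_{L,T}(\xi)$. If the first failure is due to $U(n)$, then the lattice solutions eventually exceed the same threshold. By Fatou's lemma and Proposition~\ref{pro:stoch},
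\begin{equation}\label{fail}
\bb P\big(\Omega_{L,T}(\xi)^c\big)\le C(T)L^{-1}+\liminf_{h\to0}\bb P\Big(\sup_{t\le T}\|u_h(t)\|_{-2/3}>c_*L^{1/6}\Big).
\end{equation}
The same argument applies along a subsequence of meshes, and to almost surely convergent random data independent of the noise.

Call $\xi$ \emph{regular} if $\bb P(\Omega_{L,T}(\xi))\to1$ as $L\to\infty$, for every $T$. The paths constructed with different $L$ and $T$ agree almost surely where both are defined, being limits of the same sequence. So a regular datum has a global renormalised solution. In that case $\sup_{t\le T}\|u_h(t)\|_{-2/3}$ is bounded in probability for every $T$ and every approximating sequence. Conversely, by \eqref{fail}, this boundedness for one approximating sequence implies that $\xi$ is regular.

\step{Almost every datum is regular}
By Proposition~\ref{pro:gibbs}, the laws of $(u,\|u\|_{-3/5})$ under $\mu_h$ are tight on $\bb H^{-1}\times\bb R$. Let $\mu$ be any limit point of $\mu_h$. Skorokhod's theorem gives a subsequence and random fields $\zeta_h\sim\mu_h$, $\zeta\sim\mu$ such that
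\begin{equation}\label{skor}
\zeta\in\cX\quad\text{and}\quad\zeta_h\to\zeta\quad\text{almost surely}.
\end{equation}
We take them independent of the noise.

The solution $u_h$ with datum $\zeta_h$ is stationary. Apply Propositions~\ref{pro:stoch}, \ref{pro:local} and~\ref{pro:gibbs} on each of $\lceil TL^4\rceil$ intervals. For $L_0\le L\le1/h$, this gives
\[
\bb P\Big(\sup_{t\le T}\|u_h(t)\|_{-2/3}>CL^{5/6}\Big)\lesssim_{n,T}L^{-n}.
\]
Thus $\limsup_h\bb P(\sup_{t\le T}\|u_h(t)\|_{-2/3}>r)\lesssim_Tr^{-6}$ for $r\geq1$. By \eqref{fail},
\[
\int\bb P\big(\Omega_{L,T}(\xi)^c\big)\,\mu(\mathrm d\xi)\lesssim_TL^{-1}.
\]
Summing over dyadic $L$, for each integer $T$, shows that $\mu$-almost every datum is regular.

\step{Every datum is regular}
Let $\zeta$ be a regular datum and let $\xi\in\cX$. If $\lambda_r=0$, assume that $\bar\xi=\bar\zeta$. Let $u_h$ and $u_h'$ start from $\pi_h\xi$ and $\pi_h\zeta$; note that $\pi_h$ preserves the mean. Take $L$ so large that Proposition~\ref{pro:harnack} applies to these data.

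Let $f$ be the probability, as a function of the datum, that the norm of the lattice solution exceeds $r$ before time $T$. Use Proposition~\ref{pro:local} on $[0,\tau]$, and then the Markov property and \eqref{harnack}. For $r\ge CL^{5/6}$, we obtain
\[
\bb P\Big(\sup_{t\le T}\|u_h(t)\|_{-2/3}>r\Big)\le CL^{-1}+C(L)\,\bb P\Big(\sup_{t\le T+1}\|u'_h(t)\|_{-2/3}>r\Big)^{1/2}.
\]
Take the upper limit as $h\to0$, then let $r\to\infty$, and finally $L\to\infty$. The right-hand side tends to zero, so $\xi$ is regular. For $\lambda_r>0$ this proves global existence for every datum.

\step{Continuity and the Markov property}
On $\Omega_{L,T}(\xi)$, estimate \eqref{lip} shows that for all data near $\xi$, every step satisfies the last two inequalities of \eqref{adm} strictly. The resulting paths are again limits of the scheme, and they depend continuously on the datum. Letting $L\to\infty$ gives continuity in probability.

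If $f$ is bounded and continuous on $\bb H^{-1}$, then
\begin{equation}\label{semi}
P_t^hf(\xi_h)\to P_tf(\xi)\qquad\text{whenever }\xi_h\to\xi .
\end{equation}
Together with $u_h(s)\to u(s)$ in probability, this lets us pass to the limit in the Markov property of the scheme. Such functions $f$ determine measures on $\cX$, so the solutions form a Markov process.

\step{The limit $\Theta\to0$}
Here we keep $g$ and $\gamma$ fixed and replace $W$ by $\sqrt\Theta\,W$, with $0\le\Theta\le1$. This multiplies $\theta$ and each stochastic datum by a positive power of $\Theta$, and gives $c_0=-gmL^{-2}+O(\Theta/L)$. Hence the solution of \eqref{fix} depends continuously on $\Theta$. For $\Theta=0$, equation \eqref{fix} is the mild form of \eqref{det}.

When $\Theta=0$, the energy $\cE_h$ decreases along the scheme, and $\cE_h(\pi_hu_0)$ is bounded for $u_0\in\bb H^1$. So $u_h$ is bounded in the discrete $\bb H^1$ norm, and hence in $\|\cdot\|_{-2/3}$ by Bernstein's inequality. Therefore \eqref{steps} holds at all steps for $\Theta=0$, if $L$ is large. Almost surely, \eqref{adm} then holds at all steps for small $\Theta$, with room to spare, and the paths converge as $\Theta\to0$. This completes the proof of Theorem~\ref{thmA}. \qed

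\section{Proof of Theorems~\ref{thmB} and~\ref{thmC}}\label{sec:B}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Since $\mu_h$ does not depend on $\lambda_r$, we may assume that $\lambda_r>0$. Let $\mu$ be any limit point of $\mu_h$, and indicate the gyromagnetic ratio by a superscript. By Lemma~\ref{lem:sde}, \eqref{skor} and \eqref{semi},
\begin{equation}\label{dual}
\int f'\,P_t^\gamma f\dd\mu=\int f\,P_t^{-\gamma}f'\dd\mu
\end{equation}
for bounded continuous $f,f'$ on $\bb H^{-1}$. This proves that $\mu$ is invariant, and identifies the time reversal.

\step{Proof of (i)}
Let $\xi,\zeta\in\cX$ and $t>0$. For large $L$, apply \eqref{harnack} to $P^h_{t-\tau}f$ and let $h\to0$. This gives
\[
P_tf(\xi)\le CL^{-1}+C(L)\big(P_tf(\zeta)\big)^{1/2}
\]
for continuous $f:\bb H^{-1}\to[0,1]$. It extends to Borel $f$ by approximation in $\bb L^1(P_t(\xi,\cdot)+P_t(\zeta,\cdot))$. If $P_tf(\zeta)=0$, then letting $L\to\infty$ shows that $P_tf(\xi)=0$. So the measures $P_t(\xi,\cdot)$ are mutually equivalent, and by invariance they are equivalent to $\mu$.

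Theorem~\ref{thm:Doob} now gives (i). In particular, the limit point $\mu$ is unique, so the whole sequence $\mu_h$ converges. By continuity of paths, $P_t(\xi,\cdot)$ charges any given neighbourhood of $\xi$ when $t$ is small. Hence $\mu$ has full support.

\step{Proof of (ii)}
For $\gamma=0$, reversibility is \eqref{dual}. Suppose that $\gamma\ne0$ and that the process is reversible. By \eqref{dual}, continuity in the datum and full support, $P_t^\gamma(\xi,\cdot)=P_t^{-\gamma}(\xi,\cdot)$ for all $\xi$ and $t$.

Take $L$ large, $\ep=0$ and $U(0)=L^{1/3}\phi$, where $\phi=e_3+e_1\cos2\pi x_1$. Let $U^\pm$, $\bw^\pm$ and $\Psi^\pm$ correspond to $\pm\gamma$. We work on the event $\{\Xi\le L^\kappa\}$, which is the same for both signs. There, \eqref{small} gives $w^\pm=L^{1/3}S_t\phi+O(L^\kappa)$ in $E^{3/4}$.

Apart from $-\gamma_LI(w\times\Delta w)$, every term of $\Psi$ that contains $\gamma_L$ either has degree at most one in $\bw$, or is quadratic and also contains $g_L$. Hence both components of $\Psi^+(\bw^-)-\Psi^-(\bw^-)$ equal
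\[
-2\gamma L^{-5/6}I(S_t\phi\times\Delta S_t\phi)+o(L^{-5/6}).
\]
The fields $Z$ and $Y$ do not depend on $\gamma$, and $\mathrm{Lip}\,\Psi^+\lesssim L^{-1/3}$. With $\omega_1=4\pi^2(\lambda+4\pi^2)$, it follows that
\[
U^+(1)-U^-(1)=8\pi^2\gamma e^{-\omega_1}L^{-5/6}e_2\cos2\pi x_1+o(L^{-5/6})\quad\text{in }\bb L^\infty .
\]
Consider the spatial averages of $U_2^\pm(1)\cos2\pi x_1$. Outside an event of probability $O(L^{-2})$, they are bounded by $CL^{1/3}$, and their difference has a fixed sign and modulus $\gtrsim L^{-5/6}$. Their truncations at $\pm CL^{1/3}$ therefore have different expectations for large $L$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
Let $\lambda_r=0$. By Section~\ref{sec:A}, $\mu$-almost every datum is regular, and regularity depends only on the mean. The set $\mathcal M_0$ of regular constant data is Borel, since $\bb P(\Omega_{L,T}(\xi))$ is a Borel function of $\xi$. It satisfies $\mu(\bar u\in\mathcal M_0)=1$.

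The mean is conserved, so the solutions form a Markov process on $\{\bar u\in\mathcal M_0\}$. The proof of \eqref{dual} shows that this process preserves $\mu$. Consequently, for almost every $\mathsf M$ with respect to the law of $\bar u$, the measure $\mu(\,\cdot\,|\,\bar u=\mathsf M)$ is invariant at rational times, and hence at all times by continuity of paths. Let $\mathcal M\subset\mathcal M_0$ be a Borel set of full measure consisting of such $\mathsf M$. It is dense, because $\mu$ has full support.

As in the proof of (i) above, \eqref{harnack} shows that the transition probabilities on each closed set $\{\bar u=\mathsf M\}$, $\mathsf M\in\mathcal M$, are mutually equivalent. Theorem~\ref{thm:Doob} completes the proof.
\end{proof}

\section{Appendix}

The first two lemmas are standard in the continuum. We indicate why they hold uniformly on $\bb T_{L,\ep}$; see also \cite{MP19}.

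\begin{lemma}\label{lem:LP}
Let $D$ be a product of the operators $\partial_i^\pm,\partial_i,M_i,\Lambda$, of total order $d$, where $M_i$ has order $0$ and $\Lambda$ has order $2$. For $0\le\tau\le1$, the kernel $\mathsf k$ of $K_jDS_\tau$ satisfies
\begin{equation}\label{kernel}
\int|\mathsf k(x)|(1+2^j|x|)\dd x+2^{-3j}\|\mathsf k\|_{\bb L^\infty}\lesssim2^{jd}e^{-c\tau2^{4j}}.
\end{equation}
Moreover, $\|K_jf\|_{\bb L^\infty}\lesssim2^{3j/n}\|K_jf\|_{\bb L^n}$ and $\|\pi_\ep f\|_\alpha\lesssim\|f\|_\alpha$. For $0<\alpha<1$, the norm $\|\cdot\|_\alpha$ is equivalent to the H\"older norm. Finally,
\begin{align*}
\|DS_\tau f\|_{\alpha+\beta-d}&\lesssim\tau^{-\beta/4}\|f\|_\alpha\quad(\beta\ge0),&
\|f\prec f'\|_\beta&\lesssim\|f\|_{\bb L^\infty}\|f'\|_\beta,\\
\|f\prec f'\|_{\alpha+\beta}&\lesssim\|f\|_\alpha\|f'\|_\beta\quad(\alpha<0),&
\|f\circ f'\|_{\alpha+\beta}&\lesssim\|f\|_\alpha\|f'\|_\beta\quad(\alpha+\beta>0).
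\end{align*}
\end{lemma}

\begin{proof}
The symbol of $K_jDS_\tau$ extends to a smooth function on $\bb R^3$, which is $2\pi/\ep$-periodic if $\ep>0$. It is supported in $|k|\le2^{j+1}$ and vanishes unless $\ep2^j\lesssim1$. Its derivatives of order $n$ are $\lesssim2^{j(d-n)}e^{-c\tau2^{4j}}$. Integration by parts bounds the kernel on $\ep\bb Z^3$ or $\bb R^3$, and periodisation gives \eqref{kernel}.

The lattice block $K_j\pi_\ep f$ involves a bounded number of continuum blocks, all with indices close to $j$. This gives the bound on $\pi_\ep$. Since $|k|$ is subadditive, products of blocks have the usual Fourier supports. The other estimates then follow from \eqref{kernel} as in \cite[Chapter 2]{BCD11}.
\end{proof}

\begin{lemma}\label{lem:conv}
If $0<r<\nu<3$, then
\begin{equation}\label{conv1}
\int(\br p+\br q)^{-\nu}\br{p-k}^{r-3}\dd p\lesssim(\br k+\br q)^{r-\nu}.
\end{equation}
If $0<r,r'\le3$, $\nu\ge0$ and $r+r'<\nu+3$, then
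\begin{equation}\label{conv2}
\int(\br p+\br q)^{-\nu}\br p^{r-3}\br{q-p}^{r'-3}\dd p\lesssim\br q^{r+r'-\nu-3}.
\end{equation}
\end{lemma}

\begin{proof}
A ball of radius $N\ge1$ has measure $\lesssim N^3$. For \eqref{conv1}, put $N=\br k+\br q$. Either $\br p+\br q\le N/4$ and $\br{p-k}\simeq N$, or $\br p+\br q\gtrsim N+\br{p-k}$. For \eqref{conv2}, consider separately the regions $|p|\le|q|/2$, $|q-p|\le|q|/2$, and their complement. In each case, sum over dyadic shells.
\end{proof}

\begin{theorem}[Gaussian domination \cite{FSS76}]\label{thm:FSS}
Let $1/h$ be even. Let $\nu$ be a probability measure on fields $u:\bb T_h\to\bb R^3$ with density proportional to $\exp(-\int[\frac12\sum_i|\partial_i^+u|^2+V(u)]\dd x)$, where $V$ is continuous and grows faster than quadratically. For every $\phi:\bb T_h\to\bb R^3$ with $\bar\phi=0$,
\[
\int e^{\br{u,\phi}}\nu(\mathrm du)\le\exp\big(\tfrac12\br{\phi,(-\Delta)^{-1}\phi}\big).
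\]
\end{theorem}

\begin{theorem}[Doob; see \cite{KS15}]\label{thm:Doob}
Let $P_t$ be a Markov semigroup on a Polish space, with an invariant probability measure $\nu$. Suppose that, for some $t>0$, the measures $P_t(\xi,\cdot)$ are mutually equivalent. Then $\nu$ is the only invariant probability measure, and $P_t(\xi,\cdot)\to\nu$ in total variation as $t\to\infty$, for every $\xi$.
\end{theorem}

\end{document}
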